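\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{leftmargin=*}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Lg}{\mathscr L}
\newcommand{\Ed}{\mathscr E}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title[Cutoff via almost-stationary approximations]{Cutoff for Non-Gradient and Zero-Range Particle Systems\\ via Almost-Stationary Approximations}
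\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove total variation cutoff for exclusion processes with speed change on the $d$-dimensional torus. The result holds in every dimension, at every fixed density, and for all positive finite-range rates that are reversible for the Bernoulli measures. No gradient condition or duality is assumed. The mixing time is asymptotic to $(d/2\lambda)N^2\log N$, where $\lambda$ is determined by the Green--Kubo diffusion matrix. We also prove cutoff for the zero-range process on a segment, for every non-decreasing rate function of at most linear growth. The zero-range proof develops an idea that K.~Yang introduced for the stochastic Burgers equation: compare the process with one whose law is almost stationary, and apply equilibrium estimates to the latter. We renew this comparison about $\log N$ times, each time at a smaller entropy cost.
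\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{cutoff} problem for conservative particle systems. A reversible lattice gas in a box of side $N$ relaxes through a diffusion equation $\partial_t\rho=\nabla\cdot(D(\rho)\nabla\rho)$. Its slowest density mode starts at size $N^d$ and eventually decays at a rate $\lambda N^{-2}$, where $\lambda$ is computed from $D$ at the equilibrium density. The mode becomes invisible when it reaches the size $N^{d/2}$ of equilibrium fluctuations. One therefore expects the distance to equilibrium to drop abruptly at time $(d/2\lambda)N^2\log N$.

The hydrodynamic limit does not prove this prediction. It covers only times of order $N^2$ and modes of order $N^d$, and it says nothing about total variation. Earlier work on diffusive lattice systems follows two main approaches.
\begin{itemize}
\item The first exploits a closed linear equation for the mean density. Wilson \cite{W} used the resulting eigenfunctions to bound the mixing time of simple exclusion, and Lacoin proved cutoff on the segment and on the circle \cite{L1,L2}. Caputo, Labb\'e and Lacoin \cite{CLL} treated the Gibbs sampler of one-dimensional convex interfaces, whose mean height also evolves linearly. Recently, Hermon, Kozma and Salez \cite{HKS} proved cutoff for exclusion with general one-particle rates under a broad condition on those rates. The linear structure is lost once the rates depend on the surrounding particles.
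\item The second uses logarithmic Sobolev inequalities \cite{LuY,LeeY,DP}. These survive such a dependence and give upper bounds of order $N^2\log N$, but with an unspecified constant.
\end{itemize}
For zero-range processes with nonlinear rates, cutoff is known on the complete graph \cite{MS,HS}. On the segment it is known for the constant rate, which is simple exclusion in other coordinates. We know of no published cutoff theorem for a non-gradient lattice gas, or for general zero-range rates on a lattice.

Our starting point for the zero-range process is the paper \cite{Y} of Yang, which treats a different problem, the convergence of zero-range processes to the stochastic Burgers equation. Yang conditions the invariant measure so that its height function lies close to a prescribed profile. This costs a bounded amount of entropy, so equilibrium theorems remain valid. A comparison principle then transfers them to the initial data of interest.

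For the zero-range process, we use this idea at all amplitudes between the fluctuation scale and the hydrodynamic scale. A profile that is $A$ times larger than equilibrium fluctuations costs entropy of order $A^2$. We show that the equilibrium estimates behind the linearized diffusion equation fail with probability at most $e^{-KA^2}$, for any prescribed $K$. They therefore survive the conditioning. After a time of order $N^2$ the amplitude has dropped by a known factor, and a comparison principle lets us restart from a cheaper almost-stationary law. The restart is essential, because the errors are small only relative to the entropy currently in use. For zero-range processes the comparison principle is the ordering of height functions used in \cite{Y}. For general exclusion processes there is no such order, and the proof, which has a similar structure, rests on a comparison of densities.

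We now define the two models. A function is \emph{local} if it depends on finitely many sites. We write $\tau_x$ for translation by $x$.

\begin{definition}\label{def:ex}
Fix $d\geq1$ and $\rho\in(0,1)$. Let $c_1,\dots,c_d$ be strictly positive local functions on $\{0,1\}^{\Z^d}$ such that $c_i$ does not depend on $\eta_0$ or $\eta_{e_i}$. The \emph{exclusion process with speed change} on $\T_N^d=(\Z/N\Z)^d$ has generator
\[
\Lg f(\eta)=\sum_{x\in\T_N^d}\sum_{i=1}^d\tau_xc_i(\eta)\big(f(\eta^{x,x+e_i})-f(\eta)\big),
\]
where $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged. Let $\nu$ be the Bernoulli product measure of density $\rho$, and put $\chi=\rho(1-\rho)$. Let $\pi$ be the uniform measure on configurations with $\lfloor\rho N^d\rfloor$ particles. The \emph{Green--Kubo matrix} \cite{S,FUY} is the symmetric matrix $D$ defined by
\begin{equation}\label{eq:GK}
p\cdot Dp=\frac1{2\chi}\inf_{F\text{ local}}\sum_{i=1}^d\E_\nu\Big[c_i\big(p_i(\eta_0-\eta_{e_i})+\nabla_i\Gamma_F\big)^2\Big].
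\end{equation}
Here $\nabla_if=f(\eta^{0,e_i})-f(\eta)$, and $\Gamma_F=\sum_{x\in\Z^d}\tau_xF$ is a formal sum whose gradients are finite sums. Comparison with constant rates shows that $D$ is positive definite.
\end{definition}

\begin{definition}\label{def:zr}
Fix $\rho>0$. Let $g:\Z_{\geq0}\to\R_{\geq0}$ be non-decreasing, with $g(0)=0<g(1)$ and $\sup_{k\geq1}g(k)/k<\infty$. In the \emph{zero-range process}, a site holding $k$ particles sends one to each of its neighbors at rate $g(k)$. Let $\nu$ be the product measure with marginals proportional to $\alpha^k/(g(1)\cdots g(k))$, where $\alpha<\sup g$ is chosen so that the mean is $\rho$. Such an $\alpha$ exists because $g$ is non-decreasing, and the marginals have exponential tails. Let $\chi$ be their variance and put $D=\alpha/\chi$. On the segment $\{1,\dots,N\}$, let $\pi$ be $\nu$ conditioned on having $\lfloor\rho N\rfloor$ particles.
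\end{definition}

\subsection{Main Results}
In both models $\pi$ is reversible. Let $\tmix(\e)$ be the first time at which the law of the process is within $\e$ of $\pi$ in total variation, for every initial configuration in the support of $\pi$.

\begin{theorem}\label{thm:ex}
For the exclusion process of Definition \ref{def:ex} and every $\e\in(0,1)$,
\[
\lim_{N\to\infty}\frac{\tmix(\e)}{N^2\log N}=\frac d{2\lambda},\qquad\text{where}\quad\lambda=4\pi^2\min_{p\in\Z^d\setminus\{0\}}p\cdot Dp .
\]
\end{theorem}

\begin{theorem}\label{thm:zr}
For the zero-range process of Definition \ref{def:zr} on $\{1,\dots,N\}$ and every $\e\in(0,1)$,
\[
\lim_{N\to\infty}\frac{\tmix(\e)}{N^2\log N}=\frac1{2\pi^2D}.
\]
\end{theorem}

The limits do not depend on $\e$, so both processes exhibit cutoff.

\subsection{Additional Background and Comments}
For generic rates the infimum in \eqref{eq:GK} is not attained at $F=0$. This is the \emph{non-gradient} case of Varadhan \cite{V} and Quastel \cite{Q}, in which the constant in Theorem \ref{thm:ex} has no known closed form. Theorem \ref{thm:zr} includes bounded and sublinear rates, to which the logarithmic Sobolev inequality of \cite{DP} does not apply. Its proof uses no functional inequality of that kind. We do not determine the cutoff window or profile, and we do not treat exclusion with non-product invariant measures.

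Besides \cite{Y}, we borrow the following ideas.
\begin{itemize}
\item The decomposition of the current is Varadhan's, in the form proved in \cite{FUY}. The replacement of $g$ by a linear function is the Boltzmann--Gibbs principle of \cite{BR}. We estimate the errors by the forward-backward martingale decomposition of \cite{LZ}. Estimates at intermediate amplitudes go back to work on moderate deviations such as \cite{GQ}.
\item Splitting entropy between block counts and block interiors is the two-scale method of \cite{LuY,GOVW}. Logarithmic Sobolev inequalities were used to absorb lower-order stages of mixing in \cite{LS}.
\item The final coupling for the zero-range process is a version of the area argument in \cite{L2,CLL}.
\end{itemize}

\subsection{Notation}
Constants $c,C$ may change from line to line and never depend on $N$. A \emph{sub-probability} is a positive measure of mass at most one, and $\Pp_\mu$ is the measure on paths started from $\mu$. For a function $G$ on $\T_N^d$ we put
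\[
\|G\|^2=N^{-d}\sum_xG(x)^2,\qquad X(G)=N^{-d/2}\sum_xG(x)(\eta_x-\rho).
\]
We write $X_t(G)$ for the value of $X(G)$ at time $tN^2$. A \emph{wave of frequency} $p\in\Z^d\setminus\{0\}$ is a function $G(x)=\cos(2\pi p\cdot x/N+\vartheta)$, and $\lambda_p=4\pi^2p\cdot Dp$.

The phrase \emph{for all admissible $A$} means the following. There are $A_0,\delta>0$, depending on the parameters fixed beforehand, such that the statement holds for all large $N$ and all $A\in[A_0,\delta N^{d/2}]$.

\section{Almost-Stationary Approximations}\label{sec:asa}

In this section the process lives on $\T_N^d$. It is either the exclusion process or, with $d=1$, the zero-range process on the ring. In both cases $\nu$ is reversible. The section has three parts.
\begin{itemize}
\item We write the drift of a density mode as a linear term plus errors.
\item We show that the errors are negligible under every law bounded by $e^{KA^2}\nu$. This uses only estimates under $\Pp_\nu$, because $\mu\leq e^{KA^2}\nu$ implies $\Pp_\mu\leq e^{KA^2}\Pp_\nu$.
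\item For the zero-range process, we construct such laws with a prescribed height profile by conditioning $\nu$.
\end{itemize}

\subsection{The Drift of a Mode}
Let $f$ be local with $\E_\nu f=0$ and at most linear growth. Suppose that the torus splits into $\ell$ classes such that translates of $f$ by points of one class have disjoint supports. We have $\E_\nu e^{uf}\leq e^{u^2\Var f}$ for small $u$. H\"older's inequality over the classes therefore gives
\begin{equation}\label{eq:static}
\E_\nu\exp\Big(sN^{-d/2}\sum_xG(x)\tau_xf\Big)\leq\exp\big(s^2\ell\Var(f)\|G\|^2\big)\qquad\text{if }|s|\|G\|_\infty\leq c_fN^{d/2}.
\end{equation}
For exclusion the total jump rate is at most $CN^d$. Counting the jumps into a set $F$ gives
\begin{equation}\label{eq:union}
\Pp_\nu(\text{the process visits $F$ by time $TN^2$})\leq(1+CTN^{d+2})\,\nu(F).
\end{equation}

Let $c(\eta,\eta')$ denote the jump rates. A \emph{field} is an antisymmetric function $r(\eta,\eta')$ on pairs of configurations joined by a jump. We set
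\[
\dv r(\eta)=\sum_{\eta'}c(\eta,\eta')r(\eta,\eta'),\qquad Q(r)(\eta)=\sum_{\eta'}c(\eta,\eta')r(\eta,\eta')^2 .
\]
Thus $\Lg f=\dv\nabla f$, where $\nabla f(\eta,\eta')=f(\eta')-f(\eta)$.

\begin{lemma}\label{lem:dec}
Let $G$ be a wave of frequency $p$, and let $\kappa>0$. There are functions $\Phi,W$, a field $r$ and numbers $\lambda_{p,N}\to\lambda_p$ such that
\begin{equation}\label{eq:dec}
N^2\Lg\big(X(G)+\Phi\big)=-\lambda_{p,N}X(G)+W+N^2\dv r .
\end{equation}
They have the following properties, with $c,C$ depending on $p$ and $\kappa$.
\begin{enumerate}
\item $\E_\nu e^{s\Phi}\leq e^{Cs^2/N^2}$ for $|s|\leq cN^{d/2+1}$. For the zero-range process, $\Phi=0$.
\item $\E_\nu e^{sW}\leq e^{\kappa s^2}$ for $|s|\leq cN^{d/2}$.
\item The fields $r$ and $\nabla(X(G)+\Phi)$ are bounded by $CN^{-d/2-1}$.
\item $N^2Q(r)\leq N^{-d}\sum_x\tau_xR+CN^{-2}$, where $R$ is bounded, local, independent of $N$, and $\E_\nu R\leq\kappa$.
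\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Exclusion.} We use the Hilbert space $\mathscr H$ and the forms $a^q$ of Theorem \ref{thm:closed}. Let $\hat a^q$ be the projection of $a^q$ orthogonal to the exact forms. By \eqref{eq:GK}, $\langle\hat a^p,a^q\rangle=\chi\,p\cdot Dq$. Define
\[
b_i=(Dp)_i(\eta_0-\eta_{e_i})/c_i .
\]
Then $\langle b,a^q\rangle=\chi\,p\cdot Dq$ as well. Moreover,
\[
\langle b,\nabla\Gamma_F\rangle=-\sum_i(Dp)_i\sum_x\E_\nu[(\eta_0-\eta_{e_i})\tau_xF]=0,
\]
because the sum over $x$ telescopes. By Theorem \ref{thm:closed}, $\hat a^p-b$ is orthogonal to all closed forms.

Consider local fields $Z$, supported on finitely many bonds, with $\dv Z=0$. Each defines an element $\sum_x\tau_xZ$ of $\mathscr H$. A form orthogonal to all these elements is closed. To see this, take $c(\eta,\eta')Z(\eta,\eta')$ to be the unit flow around a closed path of configurations in a box, multiplied by an arbitrary local function of the sites outside the box. It follows that $\hat a^p-b$ lies in the closure of these elements. We can thus choose $F$ and $Z$ such that the local form
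\[
v=a^p+\nabla\Gamma_F-b-\sum_x\tau_xZ
\]
has norm as small as we wish. We may assume that $\E_\nu F=0$.

Put $G^\circ(x)=-2\pi N^{-1}\sin(2\pi p\cdot x/N+\vartheta)$, so that $G(x+e_i)-G(x)=p_iG^\circ(x)+O(N^{-2})$. Let
\[
\Phi=N^{-d/2}\sum_xG^\circ(x)\tau_xF,\qquad Z_N=N^{-d/2}\sum_xG^\circ(x)\tau_xZ,\qquad W=0 .
\]
Let $b_N$ be the field whose value on the exchange across $\{x,x+e_i\}$ is
\[
N^{-d/2}\,\frac{\eta_x-\eta_{x+e_i}}{\tau_xc_i}\sum_jD_{ij}\big(G(x+e_j)-G(x)\big).
\]
We have $\dv Z_N=0$. Summation by parts gives $N^2\dv b_N=-\lambda_{p,N}X(G)$, where
\[
\lambda_{p,N}=N^2\sum_{i,j}D_{ij}\bar\zeta_i\zeta_j,\qquad\zeta_j=e^{2\pi\mathrm ip_j/N}-1 .
\]
Hence \eqref{eq:dec} holds with $r=\nabla(X(G)+\Phi)-b_N-Z_N$. Across $\{x,x+e_i\}$ this field equals
\[
N^{-d/2}\big(G^\circ(x)\tau_xv_i+O(N^{-2})\big).
\]
This gives (3), and (4) with $R=8\pi^2\sum_ic_iv_i^2$. Property (1) follows from \eqref{eq:static}.

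\emph{Zero-range.} Put $w(k)=g(k)-\alpha-D(k-\rho)$, and let $\Delta$ be the discrete Laplacian. Then
\[
\Lg X(G)=D\,X(\Delta G)+N^{-1/2}\sum_x\Delta G(x)\,w(\eta_x),
\]
and $DN^2\Delta G=-\lambda_{p,N}G$ with $\lambda_{p,N}\to\lambda_p$. Consider finitely supported fields $y$ for the process on $\{0,\dots,n-1\}$. A square-integrable function orthogonal to every $\dv y$ has zero gradient, so it depends only on the number of particles. Thus $w(\eta_0)-\E_\nu[w(\eta_0)\mid\eta_0+\dots+\eta_{n-1}]$ is an $L^2$ limit of such divergences.

By Lemma \ref{lem:ens}, we can therefore choose $n$ and $y$ such that $f=w(\eta_0)-\dv y$ has $n\Var f$ as small as we wish. Take
\[
W=N^{-1/2}\sum_xN^2\Delta G(x)\,\tau_xf,\qquad r=N^{-1/2}\sum_x\Delta G(x)\,\tau_xy,\qquad R=0 .
\]
Property (2) is \eqref{eq:static} with $\ell=2n$. Properties (3) and (4) hold because $|\Delta G|\leq CN^{-2}$ and $y$ has finite support.
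\end{proof}

\subsection{Linear Evolution under Almost-Stationary Laws}

\begin{proposition}\label{prop:lin}
Fix $p\neq0$ and $K,T,\e>0$. There is $c>0$ such that, for all admissible $A$, every wave $G$ of frequency $p$ and every sub-probability $\mu\leq e^{KA^2}\nu$,
\[
\Pp_\mu\Big(\sup_{t\leq T}\big|X_t(G)-e^{-\lambda_pt}X_0(G)\big|>\e A\Big)\leq e^{-cA^2}.
\]
\end{proposition}

\begin{proof}
We measure time in units of $N^2$. By Lemma \ref{lem:dec},
\begin{equation}\label{eq:dyn}
X_t(G)-X_0(G)+\lambda_{p,N}\int_0^tX_u(G)\,du=M_t+(\Phi_0-\Phi_t)+\int_0^tW_u\,du+N^2\int_0^t(\dv r)_u\,du,
\end{equation}
where $M$ is a martingale. Fix $\e'>0$. We claim that, if $\kappa$ is small enough, each of the last three terms stays below $\e'A$ on $[0,T]$, except with $\Pp_\nu$-probability $e^{-(K+1)A^2}$.

For $\Phi$, use property (1) with $s=A\sqrt N$, followed by \eqref{eq:union}.

For $W$, Jensen's inequality in time and property (2) give
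\[
\E_\nu\exp\Big(s\int_0^T|W_u|\,du\Big)\leq2e^{\kappa s^2T^2}.
\]
Take $s=(K+3)A/\e'$, and choose $\kappa$ so that $\kappa s^2T^2\leq A^2$.

For the last term, let $J_t$ be the sum of $r(\eta,\eta')$ over the jumps made by time $t$. Then $M'_t=J_t-N^2\int_0^t\dv r$ is a martingale with predictable quadratic variation $N^2\int_0^tQ(r)$. Let $M''$ be the same martingale for the process reversed in time on $[0,T]$, which has the same law under $\Pp_\nu$. Reversal changes the sign of the sum over jumps, so
\[
2N^2\int_0^t\dv r=-M'_t-(M''_T-M''_{T-t}).
\]
By property (4), \eqref{eq:static} and Jensen's inequality, both quadratic variations are at most $3\kappa T$, except with probability $e^{-cN^d}$. This is less than $e^{-(K+2)A^2}$ when $A\leq\delta N^{d/2}$ and $\delta$ is small. Freedman's inequality \cite{F} states that a martingale $M'$ with jumps bounded by $j$ satisfies
\begin{equation}\label{eq:fr}
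\Pp\big(\sup|M'|\geq a,\ \langle M'\rangle\leq V\big)\leq2\exp\big(-a^2/(2V+2aj)\big).
\end{equation}
For $a=\e'A/2$ we have $aj=O(1/N)$, by property (3). The bound is thus $2\exp(-c\,\e'^2A^2/\kappa T)$ with $c$ universal. This proves the claim for small $\kappa$.

Under $\Pp_\mu$, each of the three exceptional events has mass at most $e^{-A^2}$. Now fix $\kappa$. The total jump rate is at most $CN^d$. For the zero-range process this holds when there are at most $(\rho+1)N$ particles, which fails with $\nu$-probability $e^{-cN}$. Hence $\langle M\rangle_T\leq C$ by property (3). Since $M$ is a martingale from every initial state, \eqref{eq:fr} gives $\sup|M|\leq\e'A$ outside a set of $\Pp_\mu$-mass $e^{-cA^2}$.

Finally, $|X_0(G)|\leq CA$ outside a set of $\mu$-mass $e^{-A^2}$, by \eqref{eq:static}. Solve the linear equation \eqref{eq:dyn}, use $\lambda_{p,N}\to\lambda_p$, and take $\e'$ small.
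\end{proof}

\subsection{Conditioned Initial Data}
The \emph{height function} of the zero-range process satisfies $h(x)-h(x-1)=\eta_x$. It increases by one at $x$ when a particle jumps from $x+1$ to $x$, and decreases by one under the reverse jump. On the ring, we extend $\eta$ periodically and put
\[
H_t(x)=N^{-1/2}\big(h_{tN^2}(x)-\rho x\big),\qquad0\leq x\leq N.
\]
For a function $w$ on $\R/\Z$, let $w_t$ solve $\partial_tw_t=Dw_t''$ with $w_0=w$.

\begin{proposition}\label{prop:ring}
Fix a Lipschitz function $w$ on $\R/\Z$ and $T,\e>0$. There is $c>0$ such that, for all admissible $A$, the ring process has an initial law for which
\[
\Pp\big(|H_t(x)-Aw_t(x/N)|\leq\e A\ \text{ for all }t\leq T,\ 0\leq x\leq N\big)\geq1-e^{-cA^2}.
\]
\end{proposition}

\begin{proof}
Set $h_0(0)=\lfloor A\sqrt N\,w(0)\rfloor$. For a small $\e_1$ to be chosen, let $\mu$ be $\nu$ conditioned on the event
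\[
F=\big\{\max_x|H_0(x)-Aw(x/N)|\leq\e_1A\big\}.
\]
To bound $\nu(F)$, tilt each marginal exponentially so that $\eta_x$ has mean
\[
\rho+A\sqrt N\big(w(x/N)-w((x-1)/N)\big).
\]
The tilted product measure has relative entropy at most $C_wA^2$ with respect to $\nu$. By Kolmogorov's inequality it gives $F$ probability at least $1/2$, once $A$ is large in terms of $\e_1$. The entropy inequality then yields $\nu(F)\geq e^{-KA^2}$, where $K$ does not depend on $\e_1$. Hence $\mu\leq e^{KA^2}\nu$.

By Lemma \ref{lem:mod}, there is $\theta>0$, independent of $\e_1$, such that
\begin{equation}\label{eq:mod}
|H_t(x)-H_t(y)|\leq\e A/8\qquad\text{for all }t\leq T\text{ and }|x-y|\leq\theta N,
\end{equation}
except with $\Pp_\mu$-probability $e^{-A^2}$. The conserved quantity $H_t(N)-H_t(0)=X(1)$ is at most $2\e_1A$ in absolute value.

Let $e_p(x)=e^{-2\pi\mathrm ipx/N}$ and $\hat H_t(p)=N^{-1}\sum_{x=1}^NH_t(x)e_p(x)$. For $p\neq0$, summation by parts gives
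\[
N\big(1-e_p(1)\big)\hat H_t(p)=X_t(e_p)-e_p(1)X(1).
\]
The mean $\hat H_t(0)$ is a martingale, since its drift is a multiple of $\sum_x(g(\eta_{x+1})-g(\eta_x))=0$. Its jumps have size $N^{-3/2}$ and its quadratic variation is bounded. By Proposition \ref{prop:lin} and \eqref{eq:fr}, for each fixed $p\in\Z$,
\[
\sup_{t\leq T}|\hat H_t(p)-A\hat w_t(p)|\leq C\e_1A,
\]
except with probability $e^{-cA^2}$.

By \eqref{eq:mod}, a Fej\'er sum of some fixed order, independent of $\e_1$, approximates $H_t$ uniformly within $\e A/4+C\e_1A$. For a large enough order it also approximates $w_t$ within $\e/4$. Choosing $\e_1$ small completes the proof.
\end{proof}

\section{Comparison Principles}

We now develop the two tools that allow a restart from an almost-stationary law.

\subsection{Comparison of Heights}
On the segment, the boundary heights $h(0)=0$ and $h(N)=\lfloor\rho N\rfloor$ are fixed. We write $\tilde h(x)=h(x)-\rho x$.

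For each site $x$, level $j\in\Z$ and sign, take an independent Poisson process of unit intensity on $(0,\infty)^2$. A point $(t,U)$ of type $(x,j,+)$ raises $h(x)$ at time $t$ if $h(x)=j$ and $U\leq g(\eta_{x+1})$. A point of type $(x,j,-)$ lowers $h(x)$ if $h(x)=j$ and $U\leq g(\eta_x)$. We use the same points at the sites $1,\dots,N-1$ to drive segment processes, their vertical translates, and ring processes of any size larger than $N$.

\begin{lemma}\label{lem:order}
Suppose that two such processes satisfy $h\leq h'$ on $\{0,\dots,N\}$ at some time. Then this order persists for as long as it holds at $x=0$ and $x=N$.
\end{lemma}

\begin{proof}
A single point can break the order only at a site where $h(x)=h'(x)$. There $\eta_{x+1}\leq\eta'_{x+1}$ and $\eta_x\geq\eta'_x$. Since $g$ is non-decreasing, a point that raises $h$ also raises $h'$, and a point that lowers $h'$ also lowers $h$.
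\end{proof}

By the local central limit theorem, the restriction of $\pi$ to any set of at most $N/2+1$ sites has density at most $C$ with respect to $\nu$. Applying this to the two halves of the segment gives
\begin{equation}\label{eq:bridge}
\pi\big(\max|\tilde h|>B\sqrt N\big)\leq CB^{-2}\quad(B\geq1),\qquad\pi\big(\max|\tilde h|>\sqrt N\log N\big)\leq N^{-2}.
\end{equation}
Let $R_y$ be one plus the length of the run of empty sites that ends at $y$. The same density bound shows that $R_y$ has uniformly bounded moments under $\pi$.

\begin{lemma}\label{lem:coal}
For all $B,\e>0$ there is $T$ with the following property for large $N$. Let $h\geq h'$ be coupled processes on the segment, with $h'$ stationary. If $\Pp(\max\tilde h_t>B\sqrt N)\leq\e$ for some $t$, then
\[
\Pp(h_{t+TN^2}\neq h'_{t+TN^2})\leq5\e .
\]
\end{lemma}

\begin{proof}
Call a configuration \emph{regular} if $\max|\tilde h|\leq B'\sqrt N$ and $\sum_yR_y^3\leq B'N$. Choose $B'\geq\max(B,1)$ so that regular configurations have $\pi$-probability at least $1-\e/2$. At time $t$, start a further stationary process $h''$, translated upward by $n=\lceil2B'\sqrt N\rceil$. Call a time \emph{good} if $h'$ and $h''-n$ are both regular at that time.

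Let $\mathcal F$ be the event that $t$ is good and $\max\tilde h_t\leq B\sqrt N$. It has probability at least $1-2\e$. On $\mathcal F$ we have $h\leq h''$ at all later times, by Lemma \ref{lem:order}. Hence $h-h'\leq H:=5B'\sqrt N$ at all later good times.

Consider the area $a=\sum_x(h(x)-h'(x))$. Its jumps have size one, and its drift is
\[
g(\eta_N)-g(\eta'_N)-g(\eta_1)+g(\eta'_1).
\]
This is non-positive, because $\eta_1\geq\eta_1'$ and $\eta_N\leq\eta_N'$.

Let $\mathcal D=\{x:h(x)>h'(x)\}$ and $\mathcal J=\{y\in\mathcal D:\eta'_{y+1}\geq1\}$. The area decreases by one at rate at least $g(1)|\mathcal J|$. Given $x\in\mathcal D$, let $y\geq x$ be the first site with $\eta'_{y+1}\geq1$. It exists because $h'(x)<h(x)\leq h'(N)$. Since $h'(y)=h'(x)<h(x)\leq h(y)$, we have $y\in\mathcal J$. Also $y-x<R_y(\eta')$. At good times, H\"older's inequality therefore gives
\[
a/H\leq|\mathcal D|\leq\sum_{y\in\mathcal J}R_y(\eta')\leq|\mathcal J|^{2/3}(B'N)^{1/3}.
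\]
For $a\geq1$ we have $\sqrt{a-1}-\sqrt a\leq-\frac12a^{-1/2}-\frac18a^{-3/2}$ and $\sqrt{a+1}-\sqrt a\leq\frac12a^{-1/2}$. So $\sqrt a$ is a supermartingale. At good times with $a>0$, its drift is at most
\[
-\tfrac18\,g(1)H^{-3/2}(B'N)^{-1/2}.
\]
On $\mathcal F$ we have $a_t\leq HN$. The expected amount of good time after $t$ and before coalescence, on $\mathcal F$, is thus at most $CH^2N\sqrt{B'}=C'N^2$.

Each fixed time is good with probability at least $1-\e$. With probability at least $1-2\e$, at least half of $[t,t+TN^2]$ is therefore good. Markov's inequality finishes the proof when $T\geq2C'/\e$.
\end{proof}

\subsection{Comparison of Densities}
In this subsection the process is the exclusion process. Norms, entropies and the Dirichlet form $\Ed$ are taken with respect to $\pi$.

Divide $\T_N^d$ into $m^d$ boxes $B$ whose sides are $\lfloor N/m\rfloor$ or $\lceil N/m\rceil$. Let $k_B$ be the number of particles in $B$. The functions $\varphi_B=(N^d/|B|)^{1/2}\mathbf 1_B$ are orthonormal. Put
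\[
\|\eta\|_m^2=\sum_BX(\varphi_B)^2=\sum_B\frac{(k_B-\rho|B|)^2}{|B|}.
\]
We will use the elementary binomial bound
\begin{equation}\label{eq:bin}
\Pp\big(\mathrm{Bin}(n,\rho)=k\big)\geq(n+1)^{-1}\exp\big(-(k-\rho n)^2/\chi n\big).
\end{equation}
In particular, $\pi\leq CN^d\nu$.

We recall Gross's argument \cite{G,DS}. Suppose that
\begin{equation}\label{eq:lsi}
\Ent(\phi^2)\leq\tau\,\Ed(\phi,\phi)+\beta\|\phi\|_2^2
\end{equation}
for all $\phi$ supported in a set $\mathcal G$. Let $f_t$ be the density at time $t$ of the process killed on leaving $\mathcal G$. Put $q(t)=1+(q_0-1)e^{4t/\tau}$, where $q_0>1$. We have
\[
\frac d{dt}\log\|f_t\|_{q(t)}=\|f_t\|_q^{-q}\Big(\frac{q'}{q^2}\Ent(f_t^q)-\Ed(f_t,f_t^{q-1})\Big)\leq\frac{\beta q'}{q^2},
\]
because $\Ed(f,f^{q-1})\geq4(q-1)q^{-2}\Ed(f^{q/2},f^{q/2})$. If the initial sub-probability is at most $e^\Sigma\pi$, then $\|f_0\|_{q_0}\leq e^{(q_0-1)\Sigma}$. Integrating gives
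\begin{equation}\label{eq:hyp}
\|f_t\|_2\leq\exp\big((q_0-1)\Sigma+\beta\big)\qquad\text{for }t\geq\tfrac\tau4\log\tfrac1{q_0-1},\quad q_0\leq2 .
\end{equation}
By Theorem \ref{thm:ly}, \eqref{eq:lsi} holds on the whole state space with $\tau=CN^2$ and $\beta=0$. On a smaller set we can make $\tau$ much smaller.

\begin{lemma}\label{lem:reg}
There is $C_0$, depending only on the model, with the following property. For every $R\geq1$ there is $m$ such that, for every $\gamma>0$, all large $N$ and all $A\in[N^{\gamma/2},N^{d/2-\gamma}]$, the following holds.

Start from a sub-probability $\mu\leq e^{RA^2}\pi$, and keep only the paths on which $\|\eta\|_m\leq A$ throughout $[0,N^2]$. After removing a further mass of at most $e^{-A^2}$, the resulting measure at time $N^2$ is at most $e^{C_0A^2}\pi$.
\end{lemma}

\begin{proof}
Let $\phi$ be supported in $\mathcal G=\{\|\eta\|_m\leq A\}$, and let $\mathbf k=(k_B)_B$. Then
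\[
\Ent(\phi^2)=\E\big[\Ent(\phi^2\mid\mathbf k)\big]+\Ent\big(\E[\phi^2\mid\mathbf k]\big).
\]
Given $\mathbf k$, the measure $\pi$ is a product of uniform measures on the boxes. On $\mathcal G$ all box densities are $\rho+o(1)$. By Theorem \ref{thm:ly} and tensorization, the first term is at most $C(N/m)^2\Ed(\phi,\phi)$, where $C$ does not depend on $m$.

The second term is at most $\|\phi\|_2^2\max\log(1/\pi(\mathbf k))$, where the maximum is over the counts that occur in $\mathcal G$. Since $\pi(\mathbf k)\geq\nu(\mathbf k)$, the bound \eqref{eq:bin} shows that this maximum is at most
\[
A^2/\chi+m^d\log(N^d+1)\leq2A^2/\chi .
\]
So \eqref{eq:lsi} holds with $\tau=C(N/m)^2$ and $\beta=2A^2/\chi$.

Apply \eqref{eq:hyp} with $q_0=1+1/R$, and choose $m$ with $4m^2\geq C\log R$. The density $f$ at time $N^2$ then satisfies $\|f\|_2\leq e^{(1+2/\chi)A^2}$. The set where $f>\|f\|_2^2e^{A^2}$ carries mass at most $e^{-A^2}$. This gives the claim with $C_0=3+4/\chi$.
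\end{proof}

\section{Proofs of Theorem \ref{thm:ex} and Theorem \ref{thm:zr}}

\subsection{Proof of Theorem \ref{thm:ex}}
Time is measured in units of $N^2$ in this subsection. Fix a small $\gamma>0$. For large $P$, consider the orthonormal functions $\sqrt2\cos(2\pi p\cdot x/N)$ and $\sqrt2\sin(2\pi p\cdot x/N)$, where $0<|p|\leq P$ and we keep one of each pair $\pm p$. Let $Z$ be the vector of the values of $X$ on these functions. Let $Y$ be the Euclidean norm of the components of $Z$ with $\lambda_p=\lambda$. Let $\lambda'>\lambda$ be the next smallest value of $\lambda_p$.

The following lemma is one cycle of evolution and restart.

\begin{lemma}\label{lem:step}
There is $K_0$, depending only on the model, such that the following holds for every $K\geq K_0$, all $S$ large in terms of $K$, and all large $N$. Put $q=e^{-\lambda S}$, and let $A\in[N^\gamma,N^{d/2-\gamma}]$. Let $\mu\leq e^{KA^2}\pi$ be a sub-probability supported on $\{a\leq Y\leq A\}$.

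After removing a mass of at most $e^{-N^\gamma}$, the evolution of $\mu$ at time $S$ is bounded by $\exp(K_0(qA/4)^2)\,\pi$ and is supported on
\[
\{q(a-A/4)\leq Y\leq2qA\}.
\]
\end{lemma}

\begin{proof}
Put $T=S-1$. Let $m$ be given by Lemma \ref{lem:reg} for $R=Ke^{2\lambda T}$. Let $\e>0$ be small in terms of $K,T,m$, and let $P$ be large in terms of all of these. Note that $\mu\leq e^{2KA^2}\nu$. The following three statements hold outside a set of paths of mass $e^{-cA^2}$.
\begin{itemize}
\item We have $|Z_0|\leq C\sqrt K A$, where $C$ does not depend on $P$. To see this, apply \eqref{eq:static} in each direction of a $1/2$-net of the unit sphere. The size of the net does not depend on $N$.
\item We have $\|\eta_t\|_m\leq|Z_t|+\e A$ for all $t\leq S$. Indeed, split each $\varphi_B$ into its Fourier modes with $|p|\leq P$ and a remainder. The non-constant modes contribute at most $|Z_t|$ in total, by Bessel's inequality. The constant mode contributes $o(1)$, since the number of particles is fixed. The remainders have arbitrarily small norm when $P$ is large, so \eqref{eq:static} and \eqref{eq:union} control their contribution.
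\item For all $t\leq S$, the vector $Z_t$ is within $\e A$ of the vector obtained from $Z_0$ by multiplying each component by $e^{-\lambda_pt}$. This is Proposition \ref{prop:lin}.
\end{itemize}
The third statement gives $|Y_S-qY_0|\leq\e A\leq qA/4$, which proves the claim about the support. For $t\in[T,S]$, the three statements together give
\[
\|\eta_t\|_m\leq e^{-\lambda T}A+C\sqrt K\,e^{-\lambda'T}A+2\e A\leq A':=2e^{-\lambda T}A,
\]
provided that $T$ is large in terms of $K$.

At time $T$ the measure is still bounded by $e^{KA^2}\pi\leq e^{RA'^2}\pi$. Lemma \ref{lem:reg}, applied on $[T,S]$, gives the bound $e^{C_0A'^2}\pi$ after removing a mass of $e^{-A'^2}$. Since $A'=8e^\lambda(qA/4)$, we may take $K_0=64e^{2\lambda}C_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
\emph{Upper bound.} Any initial law is at most $2^{N^d}\pi$. Apply \eqref{eq:hyp} on the whole state space, with $q_0=1+N^{-3\gamma}$. After time $C\gamma\log N$, the density has $L^2$ norm at most $\exp(N^{d-3\gamma})$. Up to a mass $o(1)$, the law is then bounded by $\exp(3N^{d-3\gamma})\pi$. By \eqref{eq:static}, it is also supported on $\{Y\leq N^{d/2-\gamma}\}$, up to a mass $o(1)$.

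Now apply Lemma \ref{lem:step} repeatedly, with $K=K_0$, $a=0$ and
\[
A=(2q)^jN^{d/2-\gamma},\qquad j=0,1,2,\dots,
\]
until $A$ falls below $N^\gamma$. Each application supplies the hypothesis of the next. The number of steps is at most
\[
1+\frac{(d/2)\log N}{\lambda S-\log2}.
\]
We are left with a measure of mass $1-o(1)$ that is bounded by $\exp(N^{3\gamma})\pi$.

Apply \eqref{eq:hyp} once more, with $q_0=1+N^{-4\gamma}$. After a further time $C\gamma\log N$, the density satisfies $\|f\|_2\leq1+o(1)$ and $\|f\|_1=1-o(1)$. Hence $\|f-1\|_2\to0$. All estimates are uniform in the initial state, so
\[
\limsup_{N\to\infty}\frac{\tmix(\e)}{N^2\log N}\leq\frac{dS}{2(\lambda S-\log2)}+C\gamma .
\]
Let $S\to\infty$ and $\gamma\to0$.

\emph{Lower bound.} Let $G$ be a wave with $\lambda_p=\lambda$. Put $B=\{G>0\}$ and $u=N^{d/2-3\gamma/2}$. Let $\mu$ be $\pi$ conditioned on having $\lfloor\rho|B|+uN^{d/2}\rfloor$ particles in $B$. By \eqref{eq:bin}, $\mu\leq e^{Cu^2}\pi$.

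Under $\mu$ the particles are uniformly placed in $B$ and in its complement. So $X(G)$ has mean at least $cu$ and bounded variance. Together with \eqref{eq:static}, this shows that $cu\leq Y\leq Cu$ with probability $1-o(1)$, after adjusting $c$ and $C$.

Call a sub-probability an \emph{$A$-piece} if it is bounded by $e^{KA^2}\pi$ and supported on $\{A/2\leq Y\leq A\}$. For a large fixed $K\geq K_0$, the measure $\mu$ is, up to a mass $o(1)$, a sum of boundedly many $A$-pieces with $cu\leq A\leq Cu$.

By Lemma \ref{lem:step}, after time $S$ an $A$-piece splits into a $(qA/2)$-piece, a $qA$-piece and a $2qA$-piece, up to a mass $e^{-N^\gamma}$. We iterate this
\[
n=\Big\lfloor\frac{(d/2-3\gamma)\log N}{\lambda S+\log2}\Big\rfloor
\]
times. All amplitudes remain in $[N^\gamma,N^{d/2-\gamma}]$. The number of pieces is polynomial in $N$, so the total mass removed is $o(1)$. Thus $Y\geq N^\gamma/2$ at time $nS$ with probability $1-o(1)$.

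This event has $\pi$-probability $o(1)$, by \eqref{eq:static}. By convexity of the total variation distance, some initial configuration is at distance $1-o(1)$ from $\pi$ at time $nS$. Let $S\to\infty$ and $\gamma\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:zr}}
Put $\lambda=4\pi^2D$. Let $h$ start from the maximal height function, which has all particles at site $1$. We compare $h$ with the conditioned process of Proposition \ref{prop:ring} on a ring of size $M>N$. A fresh ring process is started at each step, and each step lasts for time $TM^2$. We write $a=A\sqrt M$ for its amplitude in units of height, so the admissible range is $A_0\sqrt M\leq a\leq\delta M$.

\begin{proof}[Proof of Theorem \ref{thm:zr}]
\emph{Upper bound.} Fix $\theta>0$, and take
\[
M=\lfloor(2+4\theta)N\rfloor,\qquad w(u)=\sin\big(2\pi(u+\theta/(2+4\theta))\big).
\]
Then $w_t=e^{-\lambda t}w$. There is $\kappa=\kappa(\theta)>0$ such that $w(x/M)\geq\kappa$ for $0\leq x\leq N$. Take $T$ with $e^{-\lambda T}\leq\kappa/8$, and use Proposition \ref{prop:ring} with error $\e_1=\kappa e^{-\lambda T}/4$.

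Suppose that $\tilde h\leq b$ at some time, where $b\geq A_1\sqrt M$ and $A_1$ is large. Start the ring process with amplitude
\[
a=\min(2b/\kappa,\ \delta M),
\]
translated upward by $\lceil b-\kappa a/2\rceil\geq0$. The following holds except with probability $e^{-ca^2/M}$. Initially, the centered ring height is at least $b+\kappa a/2-\e_1a\geq b$ on $\{0,\dots,N\}$. At $x=0$ and $x=N$ it stays above $a(\kappa e^{-\lambda T}-\e_1)\geq0$ throughout the step, while $\tilde h\leq0$ there. By Lemma \ref{lem:order}, at the end of the step
\[
\tilde h\leq b':=b-\kappa a/2+2ae^{-\lambda T}.
\]

Initially $b=\rho N$. While $a=\delta M$, each step lowers $b$ by at least $\kappa\delta M/4$, so there are boundedly many such steps. Afterwards $b'=(4/\kappa)e^{-\lambda T}b$. We stop when $b<A_1\sqrt M$. The amplitudes decrease geometrically, so the sum of the failure probabilities is as small as we wish when $A_1$ and $N$ are large. The total time is at most
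\[
TM^2\Big(O(1)+\frac{\frac12\log N}{\lambda T-\log(4/\kappa)}\Big).
\]
By Lemma \ref{lem:coal}, after a further time $O(N^2)$ the process $h$ has coalesced with a stationary process, with probability as close to one as we wish.

The reflection $x\mapsto N+1-x$ reverses the order of height functions, so the same is true of the minimal initial condition. By Lemma \ref{lem:order}, the process from any other initial condition lies between these two. It has therefore coalesced as well. Letting $T\to\infty$ and then $\theta\to0$ gives
\[
\limsup_{N\to\infty}\frac{\tmix(\e)}{N^2\log N}\leq\frac2\lambda=\frac1{2\pi^2D}.
\]

\emph{Lower bound.} Take $M=2N$. Let $w$ be the odd function on $\R/\Z$ whose restriction to $[0,\frac12]$ is the tent of height one supported on $[\frac18,\frac38]$. Then $w_t$ vanishes at $0$ and $\frac12$. Expanding in sines shows that there is $\kappa>0$ such that $w_T\geq\kappa e^{-\lambda T}$ on $[\frac18,\frac38]$ for all large $T$. Use Proposition \ref{prop:ring} with error $\e_1=\kappa e^{-\lambda T}/8$.

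Suppose that at some time
\begin{equation}\label{eq:low}
\tilde h(x)\geq a\,w(x/M)-\sqrt N\log N\qquad(0\leq x\leq N),
\end{equation}
where $\sqrt N\log^2N\leq a\leq\delta M$. This holds initially with $a=\delta M$, after decreasing $\delta$ if necessary. Start the ring process with amplitude $a$, translated downward by $\lceil2\e_1a\rceil$. Except with probability $e^{-ca^2/M}$, it starts below $h$ and stays below $h$ at $x=0$ and $x=N$. By Lemma \ref{lem:order}, at the end of the step
\[
\tilde h(x)\geq a\big(w_T(x/M)-4\e_1\big)\geq\tfrac\kappa2e^{-\lambda T}a\qquad\text{when }x/M\in[\tfrac18,\tfrac38].
\]
At the other sites we use that $h$ dominates a stationary process. By \eqref{eq:bridge}, $\tilde h\geq-\sqrt N\log N$ there, except with probability $N^{-2}$. So \eqref{eq:low} holds again, with $a$ replaced by $\frac\kappa2e^{-\lambda T}a$.

We can repeat this step
\[
\big(1-o(1)\big)\frac{\frac12\log N}{\lambda T+\log(2/\kappa)}
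\]
times while keeping $a\geq\sqrt N\log^2N$. The total failure probability is $o(1)$. At the end $\max\tilde h>\sqrt N\log N$, an event of $\pi$-probability $o(1)$ by \eqref{eq:bridge}. Each step lasts for time $4TN^2$, so letting $T\to\infty$ gives the matching lower bound $2/\lambda$.
\end{proof}

\appendix

\section{Technical Lemmas}

Both lemmas concern the zero-range process. The first is a form of the equivalence of ensembles.

\begin{lemma}\label{lem:ens}
Let $w(k)=g(k)-\alpha-D(k-\rho)$ and $S_n=\eta_0+\dots+\eta_{n-1}$. Then
\[
n\,\E_\nu\big[\E_\nu[w(\eta_0)\mid S_n]^2\big]\to0\qquad\text{as }n\to\infty.
\]
\end{lemma}

\begin{proof}
The identity $\E_\nu[g(\eta_0)f(\eta_0)]=\alpha\E_\nu f(\eta_0+1)$ shows that $w(\eta_0)$ is orthogonal to $1$ and to $\eta_0$. Hence $|\E_\nu[w(\eta_0)e^{\mathrm it\eta_0}]|\leq Ct^2$. We also have $|\E_\nu e^{\mathrm it\eta_0}|\leq e^{-ct^2}$ for $|t|\leq\pi$.

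Let $V=\sum_{x=0}^{n-1}w(\eta_x)$. By Fourier inversion, for every $s$,
\[
|\E_\nu[V;S_n=s]|\leq Cn\int t^2e^{-c(n-1)t^2}dt\leq Cn^{-1/2}.
\]
The local central limit theorem then gives $|\E_\nu[V\mid S_n]|\leq C_B$ on the event $\{|S_n-\rho n|\leq B\sqrt n\}$. The complement of this event has probability at most $CB^{-2}$, and $\E_\nu V^4\leq Cn^2$.

By exchangeability, the quantity in the statement equals $n^{-1}\E_\nu[\E_\nu[V\mid S_n]^2]$. It is thus at most $C_B^2/n+C/B$. Let $n\to\infty$ and then $B\to\infty$.
\end{proof}

The second lemma controls the spatial regularity of the height function uniformly in time, with no logarithmic loss.

\begin{lemma}\label{lem:mod}
For all $K,T,\e>0$ there is $\theta>0$ such that, on the ring and for all admissible $A$,
\[
\Pp_\nu\Big(\sup_{t\leq T}\ \max_{|x-y|\leq\theta N}|H_t(x)-H_t(y)|>\e A\Big)\leq e^{-KA^2}.
\]
\end{lemma}

\begin{proof}
Let $|G|\leq1$ be supported on at most $vN$ sites, with increments at most $\Lambda/N$, where $1\leq\Lambda\leq CN$. For $0<s\leq c\sqrt N$, put $U=e^{sX(G)}$. By \eqref{eq:static}, $\E_\nu U^2\leq e^{Cs^2v}$. A jump changes $\log U$ by at most $s\Lambda N^{-3/2}$. The product structure gives $\E_\nu[g(\eta_x)U^2]\leq C\E_\nu U^2$. So the Dirichlet form of $U$ is at most $Cs^2\Lambda^2N^{-2}e^{Cs^2v}$, and Theorem \ref{thm:kv} yields
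\begin{equation}\label{eq:max}
\Pp_\nu\Big(\sup_{t\leq T}|X_t(G)|>a\Big)\leq C\big(1+\sqrt T\,s\Lambda\big)\exp\big(-sa+Cs^2v\big).
\end{equation}
Put $\e'=\e/30$ and $K'=(K+3)/\e'$.

Suppose first that $A\geq\log N$. Apply \eqref{eq:max} to the indicator of each interval of at most $\theta N$ sites, with $s=K'A$, $a=\e A$ and $\Lambda=N$. If $CK'^2\theta\leq1$, a union bound proves the claim.

Now suppose that $A\leq\log N$. Bisect $\{0,\dots,N\}$ repeatedly until only singletons remain. Consider the difference between the averages of $H$ over an interval of generation $j$ and over its parent, or over two adjacent intervals of generation $j$. Each such difference equals $X(G)$ for some $G$ as above, with $v\leq C2^{-j}$ and $\Lambda\leq C2^j$. There are at most $C2^j$ of them.

For $j\geq j_0$, apply \eqref{eq:max} with
\[
a_j=\e'A\,2^{-(j-j_0)/6},\qquad s_j=K'A\,2^{(j-j_0)/3}.
\]
This is allowed because $s_j\leq CN^{1/3}\log N$. If $j_0$ is large, the exponent is at most
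\[
-(K+3)A^22^{(j-j_0)/6}+A^2 .
\]
The sum of these bounds over all $G$ and $j$ is at most $e^{-KA^2}$ when $A$ is large.

If $\theta$ is small, two points within distance $\theta N$ lie in equal or adjacent intervals of generation $j_0$. Off the exceptional event, their values of $H_t$ differ by at most $a_{j_0}+2\sum_{j>j_0}a_j\leq\e A$.
\end{proof}

\section{Results Quoted from the Literature}

For the exclusion process, let $\mathscr H$ be the space of tuples $v=(v_1,\dots,v_d)$ in $L^2(\nu)$, on $\Z^d$, that satisfy $v_i(\eta^{0,e_i})=-v_i(\eta)$. We call them \emph{forms}, and we use the inner product
\[
\langle v,v'\rangle=\tfrac12\sum_i\E_\nu[c_iv_iv_i'].
\]
A form assigns the value $\tau_xv_i$ to the exchange across $\{x,x+e_i\}$. It is \emph{closed} if these values sum to zero, almost surely, along every finite closed path of exchanges. It is \emph{exact} if it lies in the closure of the forms $\nabla\Gamma_F=(\nabla_i\Gamma_F)_i$ with $F$ local. For $q\in\R^d$, let $a^q_i=q_i(\eta_0-\eta_{e_i})$. The rates are bounded above and below, so the next statement does not depend on them.

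\begin{theorem}[{\cite{FUY}; see also \cite[Appendix 3]{KL}}]\label{thm:closed}
Every closed form is the sum of an exact form and $a^q$, for some $q\in\R^d$.
\end{theorem}

\begin{theorem}[\cite{LeeY}]\label{thm:ly}
Under the uniform measure on configurations of $k$ particles on $n$ sites, with $0<k<n$,
\[
\Ent(\phi^2)\leq C\log\Big(\frac{n^2}{k(n-k)}\Big)\,\frac1n\sum_{x,y}\E\big[(\phi(\eta^{x,y})-\phi(\eta))^2\big],
\]
where $C$ is universal. Consequently, for a box in $\Z^d$ with sides in $[\ell,2\ell]$ and density in a fixed compact subset of $(0,1)$,
\[
\Ent(\phi^2)\leq C\ell^2\sum_{x\sim y}\E\big[(\phi(\eta^{x,y})-\phi(\eta))^2\big].
\]
\end{theorem}

The second inequality follows from the first by writing each exchange as a product of at most $C\ell$ nearest-neighbor exchanges along a coordinate path. Each bond is used by at most $C\ell^{d+1}$ pairs.

\begin{theorem}[{\cite[Appendix 1, Section 11]{KL}}]\label{thm:kv}
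For a stationary reversible Markov chain with Dirichlet form $\Ed$, a function $U$, and $a,t>0$,
\[
\Pp\Big(\sup_{u\leq t}|U(\eta_u)|\geq a\Big)\leq\frac ea\big(\E U^2+t\,\Ed(U,U)\big)^{1/2}.
\]
\end{theorem}

\end{document}
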